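# The minimal conductivity of the surface of a topological insulator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the surface of a three-dimensional $\mathbb Z_2$ topological insulator has Kubo–Greenwood conductivity at least $e^2/\pi h$. This holds at every energy in a spectral or mobility gap of the bulk, for time-reversal invariant surface disorder of any strength. For chiral systems with winding number $\nu$, the bound at zero energy is $|\nu|e^2/\pi h$. Both constants are optimal. In the $\mathbb Z_2$ case, surface wave packets therefore spread at least diffusively. In contrast, topology does not force continuous spectrum: we construct an ergodic $\mathbb Z_2$ insulator whose surface spectrum is pure point throughout the bulk gap.

## 1. Introduction

### 1.1 Previous results

Schulz-Baldes and Stoiber [SS1] attach an index to a Callias potential, a self-adjoint operator that is invertible at infinity. In their application [SS1, §8.4] the potential is the Hamiltonian of an interface between insulators, and a nonzero index forces its gap to close. The physical prediction is stronger: the boundary of a topological insulator *conducts*, however disordered it is.

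For a two-dimensional bulk this is well understood. The Hall edge current is quantized [PS], and the edge has absolutely continuous spectrum [BW, BC]. For Hall insulators the latter holds even in a mobility gap [BY].

For a three-dimensional bulk, a metallic surface was predicted in [FKM, SRFL] and observed numerically in [BTBB, NKR]. The value $e^2/\pi h$ is the conductivity of one clean Dirac cone at its apex [LFSG]. The best rigorous results say that the boundary Hamiltonian cannot satisfy the Aizenman–Molchanov localization bound. This is proved in [PS] for complex strong invariants, in [SS2, §5.5] for weak invariants, and in [St] for all symmetry classes and mobility-gapped bulks.

Failure of that bound does not by itself give a positive conductivity. For Hall transitions, combining such arguments with multiscale analysis gives growth $T^{q/4-\mathrm{const}}$ of the $q$-th position moment [GKS, PRR], which says nothing for $q=2$. I know of no earlier theorem bounding the surface conductivity from below by the index, or deciding whether the index forces continuous surface spectrum.

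### 1.2 Setting

Let $\mathcal H=\ell^2(\mathbb Z^3;\mathbb C^n)$. Write $x=(x_\parallel,x_3)$, let $X_j$ be the position operators, and let $\chi$ project onto $x_3\ge0$. The Hilbert–Schmidt norm of the block $T_{xy}$ is $|T_{xy}|$. Schatten norms are $\|\cdot\|_q$.

Disorder is described by a probability space with a measure-preserving $\mathbb Z^2$-action. A random operator is *covariant* if this action is implemented by the ordinary or magnetic translations parallel to the surface. It is *short-range* if $|T_{xy}|\le C_k\langle x-y\rangle^{-k}$ for all $k$, with nonrandom constants. We assume:

**(H1)** $H$ on $\mathcal H$ and $\hat H$ on $\chi\mathcal H$ are self-adjoint, covariant and short-range, and $|(\hat H-\chi H\chi)_{xy}|\le C_k\langle x_3\rangle^{-k}$ for all $k$.

**(H2)** The bulk is insulating at $E$: for some $s\in(0,1]$ and all $k$,
$$\sup_{t>0}\mathbb E\,|(H-E+it)^{-1}_{xy}|^s\le C_k\langle x-y\rangle^{-k}.$$

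**(H3)** One of the following holds.

- *Class AII:* $H$ and $\hat H$ commute with an antiunitary $\Theta$ on $\mathbb C^n$ with $\Theta^2=-1$.
- *Chiral class:* $E=0$, and $H,\hat H$ anticommute with $J=1_{n/2}\oplus(-1_{n/2})$. This covers AIII, DIII and CI.

Condition (H2) is the usual mobility gap condition. It holds with $s=1$ in a spectral gap.

We use the standard strong index [PS, GS]. For $a\in\mathbb C\setminus\mathbb Z[i]$, let $D_1,D_2,D_3$ multiply by the components of the unit vector from $(\operatorname{Re}a,\operatorname{Im}a,-\frac12)$ to $x$. Put
$$z=D_1+iD_2,\qquad \mathbf D=\begin{pmatrix}D_3&z^*\\ z&-D_3\end{pmatrix},\qquad \Pi=\tfrac12(1+\mathbf D).$$
Let $\Sigma=\operatorname{sgn}(H-E)=1-2P$. In class AII put $u=\Sigma$. In the chiral class write $\Sigma=\begin{pmatrix}0&u^*\\u&0\end{pmatrix}$. With $\mathcal F=\Pi u\Pi+1-\Pi$, define
$$N=\dim\ker\mathcal F \bmod 2\in\{0,1\}\quad\text{(AII)},\qquad N=|\operatorname{Ind}\mathcal F|\quad\text{(chiral)}.$$
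This is almost surely well defined and independent of $a$ (see §§4–5). We assume it is almost surely constant, as it is for ergodic disorder.

Fix $0<\delta<s$. For $0<\eta\le1$ let $W=\lceil\eta^{-\delta}\rceil$, let $p$ project onto $0\le x_3<W$, and let $\hat G=(\hat H-E+i\eta)^{-1}$. The *surface conductivity* in direction $j=1,2$ is
$$\sigma_j(E,\eta)=\frac{\eta^2}{\pi}\,\mathbb E\sum_{x:\,x_\parallel=0}\ \sum_y y_j^2\,|(p\hat Gp)_{xy}|^2 .$$
This is the Kubo–Greenwood formula in the form of [AG], applied to the first $W$ layers. The units are $e=\hbar=1$, so $e^2/h=1/2\pi$. Changing $\delta$ changes $\sigma_j$ by $o(1)$ as $\eta\to0$ (§5). If $\hat H$ itself satisfied (H2), then $\sigma_j$ would tend to zero.

### 1.3 Results

**Theorem 1 (minimal conductivity).** Assume (H1)–(H3). There is a constant $C$, depending only on $n,s,\delta$ and the constants in (H1) and (H2), such that for $0<\eta\le 1$
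$$\big(\sqrt{\sigma_1}+C\eta^{(s-\delta)/2}\big)\big(\sqrt{\sigma_2}+C\eta^{(s-\delta)/2}\big)\ge\frac N{2\pi^2}.$$
In particular,
$$\liminf_{\eta\downarrow0}\frac{\sigma_1(E,\eta)+\sigma_2(E,\eta)}2\ \ge\ \frac{N}{2\pi^2}=\frac N\pi\,\frac{e^2}h .$$

**Corollary 2 (diffusive lower bound).** In class AII, suppose that (H2) holds uniformly, with $N=1$, for $E$ in a compact interval $I$. Let $g\in C_c^\infty(\mathbb R)$ equal $1$ near $I$. With $W=\lceil(2T)^\delta\rceil$, put
$$M(T)=\frac1T\int_0^\infty e^{-t/T}\,\mathbb E\sum_{\substack{x_\parallel=0\\0\le x_3<W}}\sum_y|y_\parallel|^2\,\big|\big(e^{-it\hat H}g(\hat H)\big)_{yx}\big|^2dt .$$
Then $\liminf_{T\to\infty}M(T)/T\ge 2|I|/\pi^2$.

**Theorem 3.**

(a) Theorem 1 is sharp. For $N=1$ in class AII, and for every $N\ge1$ in the chiral class, there is a periodic model with $\sigma_j(0,\eta)\to N/2\pi^2$ for $j=1,2$.

(b) There is an ergodic class AII model satisfying (H1), with bulk gap $(-1,1)$ and $N=1$, which has the following property. Almost surely, the spectral subspace of $\hat H$ for $(-1,1)$ has an orthonormal basis of eigenfunctions that decay faster than every power.

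Theorem 1 and Corollary 2 apply to the model in (b). Its disorder has long-range correlations, and I do not determine the spectral type for independent disorder. I also do not claim that $\sigma_j$ has a finite limit, and I do not treat the $\mathbb Z_2$ index of class CII.

### 1.4 The idea

Put $h=(\hat H-E)/\eta$. Then $4\pi\sigma_j$ is essentially the noncommutative Dirichlet energy of the Cayley transform $U=(h-i)(h+i)^{-1}$. If $F$ is the phase of $X_1+iX_2-a$, then
$$(h+i)(UF+FU)(h+i)=2(hFh+F).$$
The right side is twice a Schur complement of $\begin{pmatrix}h&F^*\\F&-h\end{pmatrix}$, a bounded version of the even Callias operator of [SS1]. So the index forces $UF+FU$ to have a kernel.

The kernel survives if $F$ is replaced by $Z-a$, where $Z=X_1+iX_2$. Hence almost every $a\in\mathbb C$ is an eigenvalue of the single operator $\frac12(Z+U^*ZU)$. An area inequality turns this abundance of eigenvalues into a sharp energy bound. No trace formula for the index is needed, which is why the argument handles $\mathbb Z_2$.

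For integer indices, the energy bound is the familiar inequality between quantum metric and Chern number. For periodic projections a $\mathbb Z_2$ version was obtained from Wilson loops in [YHB]. Other borrowed ideas are credited where they are used.

## 2. An area inequality

The proof of the following lemma adapts the graph argument of Berger and Shaw [BS].

**Lemma 4.** Let $A$ be bounded, with $[A,A^*]$ trace class. Let $\mathcal O\subset\mathbb C$ be bounded, open and connected. Suppose that $A-a$ is Fredholm and $\dim\ker(A-a)\ge N$ for all $a\in\mathcal O$. Then the positive part of $[A,A^*]$ satisfies
$$\operatorname{Tr}\,[A,A^*]_+\ge N|\mathcal O|/\pi .$$

*Proof.* Assume $N\ge1$. Let $m\ge N$ be the minimal kernel dimension, attained at $a_0$. Choose a bounded map $R_+$ into $\mathbb C^m$ that is bijective on $\ker(A-a_0)$. Choose an isomorphism $R_-$ from some $\mathbb C^{m'}$ onto a complement of $\operatorname{ran}(A-a_0)$. The holomorphic Fredholm family
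$$\mathcal G(a)=\begin{pmatrix}A-a&R_-\\R_+&0\end{pmatrix}$$
is invertible at $a_0$, and hence outside a discrete subset of $\mathcal O$. Wherever it is invertible, $R_+$ is injective on $\ker(A-a)$, and so bijective by minimality of $m$. Thus $\mathcal G(a)^{-1}(0,v)=(\psi(a)v,0)$, where $\psi$ is holomorphic and
$$(A-a)\psi(a)=0,\qquad R_+\psi(a)=1 .$$

Take finitely many disjoint closed discs in the domain of $\psi$, with centres $a_j$ and radii $r_j$. By Vitali's covering theorem, $\pi\sum r_j^2$ can be made arbitrarily close to $|\mathcal O|$. Let $S_0$ be the backward shift on $\ell^2(\mathbb N_0)\otimes\mathbb C^m$, and put $S=\bigoplus_j(a_j+r_jS_0)$. Then $[S,S^*]$ has finite rank and trace $m\sum r_j^2$.

On the $j$-th summand define
$$\Psi(e_k\otimes v)=r_j^k\,\psi^{(k)}(a_j)v/k! .$$
Cauchy's estimates show that $\Psi$ is trace class. Differentiating the eigenvalue equation gives $A\Psi=\Psi S$.

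The map $\Psi$ is injective. Indeed, $\ker\Psi$ is closed and $S$-invariant. By Runge's theorem it is invariant under the projections onto the summands, and so under each backward shift. On a summand, $R_+\Psi$ extracts the zeroth coefficient. Hence all coefficients of a vector in $\ker\Psi$ vanish.

Let $T=A\oplus S$, and let $Q_t$ project onto the $T$-invariant graph $\{(t\Psi\varphi,\varphi)\}$. With $\gamma_t=(1+t^2\Psi^*\Psi)^{-1}$,
$$Q_t=\begin{pmatrix}t^2\Psi\gamma_t\Psi^*&t\Psi\gamma_t\\t\gamma_t\Psi^*&\gamma_t\end{pmatrix}.$$
So $T_t=TQ_t=Q_tTQ_t$ differs from $T_0=0\oplus S$ by a trace class operator. This gives $\operatorname{Tr}[T_t,T_t^*]=\operatorname{Tr}[S,S^*]$. Moreover,
$$[T_t,T_t^*]=Q_tTQ_tT^*Q_t-Q_tT^*TQ_t\le Q_t[T,T^*]Q_t .$$
Taking traces,
$$m\sum r_j^2\le\operatorname{Tr}[A,A^*]_++\operatorname{Tr}(\gamma_t[S,S^*]).$$
Since $\Psi$ is injective, $\gamma_t\to0$ strongly as $t\to\infty$, and the last term tends to zero. ∎

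## 3. The energy cost of a surface index

In this section the Hilbert space is $\ell^2(\mathbb Z^2;\mathfrak h)$. The fibre $\mathfrak h$ is separable, possibly infinite-dimensional, and carries $\Theta$ or $J$.

Write $T^\tau=\Theta T^*\Theta^{-1}$, and call $T$ *self-dual* if $T^\tau=T$. The map $\tau$ is linear and reverses products. Scalar multiplication operators are self-dual. We use the following fact [AS, SB].

> **(P)** The parity of $\dim\ker T$ is constant along norm-continuous paths of self-dual Fredholm operators. In particular, self-dual compact perturbations preserve it.

Let $F=F_a$ be the phase of $X_1+iX_2-a$, for $a\notin\mathbb Z[i]$. Call a unitary $U$ *admissible* if $[F_a,U]$ is compact for all such $a$, and $U^\tau=U$ (AII) or $JUJ=U^*$ (chiral). In the chiral case $R=\frac12(1+JU)$ is a projection. Define
$$\operatorname{ind}U=\dim\ker(UF+FU)\bmod2\quad\text{(AII)},\qquad \operatorname{ind}U=|\operatorname{Ind}RFR|\quad\text{(chiral)},$$
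where $RFR$ acts on $\operatorname{ran}R$. This index is invariant under admissible homotopies. It does not depend on $a$, since $a\mapsto F_a$ is norm-continuous on a connected set.

**Lemma 5.** Let $U$ be admissible, and let $Y$ be a bounded scalar multiplication operator with $\operatorname{Re}F^*Y\ge c>0$. Then $UY+YU$ is Fredholm and $\dim\ker(UY+YU)\ge\operatorname{ind}U$.

*Proof.* Modulo compact operators, $F^*U^*(UY+YU)$ equals $F^*Y+U^*F^*YU$. This operator has real part at least $2c$, so it is invertible. The same argument applies along the segment from $F$ to $Y$. In class AII the claim now follows from (P).

In the chiral class,
$$J(UY+YU)=2(RYR-R^\perp YR^\perp).\tag{1}$$
For $Y=F$ the two compressions have opposite indices, because their direct sum is a compact perturbation of $F$. The indices are constant along the segment. So one of the two compressions has index $\operatorname{ind}U$. ∎

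Let $q_x$ project onto the fibre over $x\in\mathbb Z^2$. For covariant $T$ put
$$\|T\|_{\mathcal T}^2=\mathbb E\|q_0T\|_2^2,\qquad \mathcal E_j(T)^2=\sum_{y\ne0}y_j^2\,\mathbb E\|q_0Tq_y\|_2^2 .$$
By stationarity $\|T^*\|_{\mathcal T}=\|T\|_{\mathcal T}$, so $\|ATB\|_{\mathcal T}\le\|A\|\,\|T\|_{\mathcal T}\|B\|$. Operator norms here are essential suprema over the disorder. Since $\mathcal E_j(T)=\lim_{t\downarrow0}t^{-1}\|e^{itX_j}Te^{-itX_j}-T\|_{\mathcal T}$, we obtain
$$\mathcal E_j(ST)\le\mathcal E_j(S)\|T\|+\|S\|\,\mathcal E_j(T).\tag{2}$$

**Proposition 6.** Let $U$ be covariant and almost surely admissible, with $\operatorname{ind}U=N$. Suppose that $m(y)=\mathbb E\|q_0Uq_y\|_2^2$ is finite for $y\neq0$ and decays faster than every power. Then
$$\mathcal E_1(U)\,\mathcal E_2(U)\ge 2N/\pi .$$

*Proof.* Let $f(t)=\min(\max(t,0),L)$ and $f_j=f(X_j)$. Put
$$Z=f_1+if_2,\qquad A=\tfrac12(Z+U^*ZU).$$
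Let $\mathcal O$ be the square $(0,L)^2$ with its lattice points removed. For $a\in\mathcal O$ we have $\operatorname{Re}F_a^*(Z-a)\ge c(a)>0$. This follows from
$$(x_j-a_j)(f(x_j)-a_j)\ge|x_j-a_j|\min(|x_j-a_j|,\,a_j,\,L-a_j).$$
Also $2U(A-a)=U(Z-a)+(Z-a)U$. By Lemma 5, $A-a$ is Fredholm with kernel dimension at least $N$.

Write $A=A_1+iA_2$, where $A_j=f_j+B_j$ and $B_j=\frac12U^*[f_j,U]$ is self-adjoint. The operators $f_1,f_2$ commute, and so do their conjugates $f_1+2B_1$ and $f_2+2B_2$. Hence $[A_1,A_2]=-[B_1,B_2]$, that is,
$$[A,A^*]=2i[B_1,B_2].$$

Next we estimate $4B_1B_2=\sum_x(q_x[f_1,U])^*(q_x[f_2,U])$. By covariance, $\mathbb E\|q_x[f_j,U]\|_2^2=g_j(x_j)^2$, where
$$g_j(t)^2=\sum_{y\ne0}|f(t)-f(t+y_j)|^2m(y)\le\mathcal E_j(U)^2 .$$
If $t$ has distance $d$ from $[0,L]$, only $|y|>d$ contribute. Thus $\sum_{t\in\mathbb Z}g_j(t)\le L\mathcal E_j(U)+C$, with $C$ independent of $L$. By Cauchy–Schwarz,
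$$4\,\mathbb E\|B_1B_2\|_1\le\sum_xg_1(x_1)g_2(x_2)\le(L\mathcal E_1(U)+C)(L\mathcal E_2(U)+C).$$

In particular $B_1B_2$ and its adjoint $B_2B_1$ are almost surely trace class. By Lidskii's theorem they have the same trace, so $\operatorname{Tr}[A,A^*]=0$. Lemma 4 now gives
$$NL^2/\pi\le\operatorname{Tr}[A,A^*]_+=\|[B_1,B_2]\|_1\le2\|B_1B_2\|_1 .$$
Take expectations, divide by $L^2$, and let $L\to\infty$. ∎

## 4. The surface index equals the bulk index

From now on we set $E=0$, by shifting $H$ and $\hat H$. We apply §3 with $\mathfrak h=\ell^2(\mathbb Z;\mathbb C^n)$. In a spectral gap, bulk–boundary correspondence is known in K-theoretic form [PS, Ku]. We need it for the concrete index of §3 and in a mobility gap, so we give a direct proof. Related homotopies in two dimensions appear in [BSS], and related algebras in [CS].

This section is deterministic. Let $\mathcal K$ denote the compact operators. Let $\mathcal D$ be the C\*-algebra of operators that commute with $D_1,D_2,D_3$ modulo $\mathcal K$. It contains all short-range operators. Put
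$$\rho=|z|,\qquad v_\pm=\sqrt{(1\pm D_3)/2},\qquad \mathcal I=\overline{\rho\mathcal D+\mathcal K}.$$
Then $\mathcal I$ is an ideal in $\mathcal D$. Neither algebra depends on $a$, since changing $a$ changes $D_j$ by a compact operator. We note three facts.

- If $T\in\mathcal I$, then $[F,T]$ is compact, because $F\rho=z$.
- We have $\chi-v_+^2\in\mathcal I$, because $|\chi-v_+^2|\le\rho^2$. So $\chi$ is central modulo $\mathcal I$.
- We have $\hat H-\chi H\chi\in\mathcal I$, because $(1-\rho)\langle X_3\rangle^{-1}$ is compact.

**Proposition 7.** Suppose that $\ker H=0$ and $P\in\mathcal D$. Let $\phi:\mathbb R\to\mathbb R$ be continuous, with $\phi(-\lambda)=\pi-\phi(\lambda)$. Put $K=\phi(H)-\pi P$ and $K_+=\chi K\chi$. Then
$$U=e^{iK_+}\big(e^{-2i\phi(\hat H)}\oplus1\big)e^{iK_+}\tag{3}$$
is admissible, and $\operatorname{ind}U=N$.

*Proof.* **Step 1: removing the boundary condition.** Let $\Sigma_0=1$ in class AII, and $\Sigma_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ in the chiral class. Write $\Sigma_0=1-2P_0$, and put
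$$c=v_+\Sigma v_++v_-\Sigma_0v_-,\qquad\theta=\arccos c,\qquad\Phi=\phi(\hat H)\oplus\pi P_0 .$$
The last direct sum refers to the two half-spaces. Modulo $\mathcal I$, the continuous functional calculus gives
$$\theta\equiv\pi\big(\chi P+(1-\chi)P_0\big),\qquad\Phi\equiv\theta+\chi K .$$
Hence the unitaries
$$U_t=e^{itK_+}e^{-2i(t\Phi+(1-t)\theta)}e^{itK_+},\qquad 0\le t\le 1,$$
lie in $1+\mathcal I$. In class AII they are self-dual. In the chiral class, conjugation by $J$ maps $(K_+,\Phi,\theta)$ to $(-K_+,\pi-\Phi,\pi-\theta)$, so $JU_tJ=U_t^*$. Thus every $U_t$ is admissible, and $\operatorname{ind}U=\operatorname{ind}U_0$ with $U_0=e^{-2i\theta}$.

**Step 2: a Callias-type matrix.** Put $b=v_+uv_++v_-^2$ and $r=\sqrt{1-b^*b}$. We have
$$\tfrac12e^{i\theta}(U_0F+FU_0)e^{i\theta}=\cos\theta\,F\cos\theta+\sin\theta\,F\sin\theta .$$
In class AII, $c=b$, so the right side is $b^*Fb+rFr$.

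In the chiral class, $c=\begin{pmatrix}0&b^*\\b&0\end{pmatrix}$ and $JU_0=-e^{i\theta}Je^{-i\theta}$. So $R^\perp FR^\perp$ is unitarily equivalent to the upper left block of $e^{-i\theta}Fe^{i\theta}$. This block is again $b^*Fb+rFr$.

That operator is a Schur complement of
$$M_1=\begin{pmatrix}rFr&b^*\\b&-F^*\end{pmatrix}.$$
Therefore $\operatorname{ind}U$ equals $\dim\ker M_1\bmod 2$ in class AII, and $|\operatorname{Ind}M_1|$ in the chiral class.

**Step 3: a homotopy.** Let $M_0$ be any compact perturbation of
$$\begin{pmatrix}\frac12(1-u^*)z&b^*\\b&-\frac12(1-u)z^*\end{pmatrix}.\tag{4}$$
We claim that $M_t=(1-t)M_0+tM_1$ is Fredholm for $0\le t\le1$. It suffices to check invertibility in each irreducible representation of $\mathcal D/\mathcal K$. There the $D_j$ are scalars.

If $\rho=0$, then $b$ is unitary and $r=0$. The upper left entry of $M_t$ vanishes, so $M_t$ is invertible.

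If $\rho\ne0$, then $F=z/\rho$ is a scalar, and all entries are functions of $u$. Put $w=\rho(1-u)/2$. Then $\operatorname{Re}w\ge0$ and $r^2=1-|b|^2=|w|^2$. Moreover,
$$-\det M_t=|b|^2+\big((1-t)w^*+t|w|^2\big)\big((1-t)w+t\big).$$
The real part of this is at least $|b|^2+\frac12|w|^2\ge\frac12$. The claim follows.

**Step 4: the bulk index.** In the chiral class, modulo $\mathcal K$,
$$\mathcal F\equiv1+(u-1)\Pi\equiv\begin{pmatrix}b&\frac12(u-1)z^*\\\frac12(u-1)z&ub^*\end{pmatrix}.$$
Multiplying the second row by $u^*$ and exchanging the rows gives (4). So $\operatorname{Ind}M_1=\operatorname{Ind}\mathcal F$.

In class AII choose
$$M_0=\begin{pmatrix}PzP&P^\perp-PD_3P\\P^\perp-PD_3P&-Pz^*P\end{pmatrix}.$$
Then every $M_t$ is self-dual, and $\ker M_0$ is the kernel of $P\mathbf DP$ on $\operatorname{ran}P\otimes\mathbb C^2$. Consider $\mathcal V=\ker(\Sigma\mathbf D+\mathbf D\Sigma)$. The involutions $\Sigma$ and $\mathbf D$ preserve $\mathcal V$ and anticommute on it. So each of their eigenspaces in $\mathcal V$ has dimension $\frac12\dim\mathcal V$. The eigenspace $\Sigma=-1$ is $\ker M_0$, and the eigenspace $\mathbf D=1$ is $\ker\mathcal F$. Now apply (P). ∎

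## 5. Proofs of Theorem 1 and Corollary 2

Take $\phi(\lambda)=\arg(\lambda+i\eta)\in(0,\pi)$ in (3). Let $G=(H+i\eta)^{-1}$, and extend $\hat G$ by zero to $\mathcal H$. Then
$$U=e^{iK_+}\hat Ue^{iK_+},\qquad\hat U=1-2i\eta\hat G,\qquad e^{-2iK}=1-2i\eta G .$$
We show that the factors $e^{iK_+}$ cancel $\hat U$ deep in the bulk and carry almost no energy near the surface.

**Step 1: the bulk correction is small.** Combining (H2) with $\|(H+it)^{-1}\|\le1/t$ gives
$$\mathbb E|(H+it)^{-1}_{xy}|\le C_kt^{s-1}\langle x-y\rangle^{-k}.\tag{5}$$
As $t\to0$, the operator $it(H+it)^{-1}$ converges strongly to the projection onto $\ker H$. So $\ker H=0$ almost surely. Next,
$$K=\arctan(\eta/H)=\int_0^\eta\operatorname{Re}(H+it)^{-1}dt .$$
Hence $\|K\|\le\pi/2$ and
$$\mathbb E|K_{xy}|\le C_k\eta^s\langle x-y\rangle^{-k}.\tag{6}$$

Let $K^{(v)}$ be the part of $K$ with $y-x=v$. Since $|D_j(x)-D_j(x+v)|\le C|v|/\langle x\rangle$, (6) gives $\sum_v\mathbb E\|[D_j,K^{(v)}]\|_4<\infty$. Thus $K$, and with it $P$, lies in $\mathcal D$ almost surely. Proposition 7 applies and gives $\operatorname{ind}U=N$.

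We also need (6) for exponentials. For $T=tK$ or $T=tK_+$ with $|t|\le1$, and for $x\ne y$,
$$\mathbb E|(e^{iT})_{xy}|\le C_k\eta^s\langle x-y\rangle^{-k}.\tag{7}$$
To see this, let $\ell=|x-y|$ and $m\ge 1$. For $0\le j\le m$, let $\beta_j$ project onto the closed ball of radius $j\ell/2m$ about $y$. Insert $1=\beta_j+(1-\beta_j)$ after the $j$-th application of $T$, and stop at the first factor $1-\beta_j$. This gives
$$\|(1-\beta_m)T^m\beta_0\|\le2^{m-1}\sum_{j=1}^m\|(1-\beta_j)T\beta_{j-1}\| .$$
By (6), each term of the sum has expectation at most $C_k\eta^s\ell^3(m/\ell)^k$. Summing over $m$ with weights $1/m!$ proves (7).

**Step 2: $U-1$ lives near the surface.** Put $d(x,y)=\eta|x_\parallel-y_\parallel|+|x_3-y_3|$. Let $\mathcal W$ consist of the $\eta$-dependent random operators for which there is an $m$ such that
$$\|T\|\le C\eta^{-m},\qquad\mathbb E|T_{xy}|\le C_k\eta^{-m}\langle d(x,y)\rangle^{-k}\quad\text{for all }k .$$
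Define $\mathcal J\subset\mathcal W$ by requiring an extra factor $\langle x_3\rangle^{-k}$ in the second bound. Define $\mathcal N\subset\mathcal J$ by requiring an extra factor $\eta^k\langle x_3\rangle^{-k}$. For $S,T\in\mathcal W$,
$$\mathbb E|(ST)_{xy}|\le C\eta^{-m}\sum_{x'}(\mathbb E|S_{xx'}|)^{1/2}(\mathbb E|T_{x'y}|)^{1/2},\qquad\sum_{x'}\langle d(x,x')\rangle^{-4}\le C\eta^{-2}.$$
So $\mathcal W$ is a \*-algebra, and $\mathcal J$ and $\mathcal N$ are \*-ideals in it. Also $[\chi,\mathcal W]\subset\mathcal J$. By (5)–(7), the operators $G$, $K$, $e^{itK}$ and $e^{itK_+}$ belong to $\mathcal W$, uniformly in $|t|\le1$.

Let $\Gamma=\chi H-\hat H\chi$. By (H1), $|\Gamma_{xy}|\le C_k\langle x-y\rangle^{-k}\langle x_3\rangle^{-k}$. The resolvent identities $\hat G=\chi G+\hat G\Gamma G$ and $\hat G=G\chi+G\Gamma^*\hat G$ give
$$\hat G=\chi G+G\chi\Gamma G+G(\Gamma^*\hat G\Gamma)G .$$
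The $k$-fold commutator of $\hat G$ with $X_j$ has norm at most $C_k\eta^{-k-1}$. Hence $|\hat G_{xy}|\le C_k\eta^{-1}\langle\eta(x-y)\rangle^{-k}$. Since $\Gamma$ decays in depth, $\Gamma^*\hat G\Gamma\in\mathcal J$. We conclude that
$$\hat G-\chi G\in\mathcal J.\tag{8}$$
By Duhamel's formula,
$$e^{iK_+}\chi-\chi e^{iK}=i\int_0^1e^{itK_+}(K_+-\chi K)e^{i(1-t)K}dt\in\mathcal J .$$
So, modulo $\mathcal J$, we have $U\equiv1-\chi+\chi e^{iK}e^{-2iK}e^{iK}=1$.

For each fixed $\eta$, the relation $U-1\in\mathcal J$ gives the decay required in Proposition 6. Therefore
$$\mathcal E_1(U)\,\mathcal E_2(U)\ge2N/\pi.\tag{9}$$

**Step 3: comparison with the conductivity.** Let $p'$ project onto $0\le x_3<W/2$. The operators $U-1$ and $e^{iK_+}-1$ are supported in the upper half-space. Since $W\ge\eta^{-\delta}$, the operators $U-1-p'(U-1)p'$ and $p'e^{\pm iK_+}(1-p)$ lie in $\mathcal N$. Thus
$$U\equiv1-p'+(p'e^{iK_+}p)(p\hat Up)(pe^{iK_+}p')\pmod{\mathcal N}.$$
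On $\mathcal N$, $\mathcal E_j$ is $O(\eta^k)$ for every $k$. By (7), each of the two outer factors has $\mathcal E_j^2\le CW\eta^s$. By definition, $\mathcal E_j(p\hat Up)^2=4\pi\sigma_j$. All three factors are contractions, so (2) gives
$$\mathcal E_j(U)\le\sqrt{4\pi\sigma_j}+C\eta^{(s-\delta)/2}.$$
Together with (9), this proves the first claim of Theorem 1. The second follows from $(\sqrt{\sigma_1}+\epsilon)(\sqrt{\sigma_2}+\epsilon)\le\big(\sqrt{(\sigma_1+\sigma_2)/2}+\epsilon\big)^2$. ∎

By (5) and (8), each layer beyond depth $W$ contributes $O(\eta^s)$ to the conductivity. So replacing $\delta$ by $\delta'\in(\delta,s)$ changes $\sigma_j$ by $O(\eta^{s-\delta'})$, as claimed in §1.2.

*Proof of Corollary 2.* Put $\eta=1/2T$. For $E\in I$, the functions $(1-g(\lambda))/(\lambda-E+i\eta)$ are smooth, uniformly in $E$ and $\eta$. Cut them off outside the spectrum and use their Fourier representation. This gives $\|[X_j,\hat G(1-g(\hat H))]\|\le C$.

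Replacing $\hat G$ by $\hat Gg(\hat H)$ therefore changes $\sqrt{\sigma_j}$ by $O(\eta\sqrt W)=o(1)$. Call the result $\sigma_j^g$. Plancherel's theorem in the variable $E$ gives
$$\int_I\frac{\sigma_1^g+\sigma_2^g}2\,dE\le\eta^2\,T\,M(T)=\frac{M(T)}{4T}.$$
Theorem 1 is uniform on $I$, so the left side is at least $|I|/2\pi^2-o(1)$. ∎

## 6. Sharpness

We first realize a given two-dimensional unitary as a surface.

**Lemma 8.** Let $U$ be a short-range self-dual unitary on $\ell^2(\mathbb Z^2;\mathbb C^m)$. Let $S$ be the shift $x_3\mapsto x_3+1$, and put
$$\mu=1+\operatorname{Re}U,\qquad H_U=\begin{pmatrix}\operatorname{Im}U&S^*+\mu\\S+\mu&-\operatorname{Im}U\end{pmatrix},\qquad\hat H_U=\chi H_U\chi .$$
Then $H_U$ is of class AII, has no spectrum in $(-1,1)$, and has $N=\operatorname{ind}U$. The part of $\hat H_U$ in $(-1,1)$ is unitarily equivalent to $-\operatorname{Im}U$ on the spectral subspace $\operatorname{Re}U<0$. The equivalence is
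$$\iota\psi=\Big(0,\ \big(\sqrt{1-\mu^2}\,(-\mu)^{x_3}\psi\big)_{x_3\ge0}\Big).$$

*Proof.* Both $\operatorname{Re}U$ and $\operatorname{Im}U$ commute with $\Theta$. For the spectral claims we may treat $U$ as a number $e^{i\alpha}$. The square of $H_U$ is diagonal, with entries $\sin^2\alpha+(S+\mu)^*(S+\mu)$ and $\sin^2\alpha+(S+\mu)(S+\mu)^*$. The same holds for $\hat H_U$, with $S$ the unilateral shift.

For either shift, $(S+\mu)^*(S+\mu)\ge(1-\mu)^2=\cos^2\alpha$. So the square is at least $1$, except on the kernel of $S^*+\mu$ in the second component. For the bilateral shift this kernel is zero. For the unilateral shift it is $\operatorname{ran}\iota$, and there $\hat H_U$ acts as $-\operatorname{Im}U$.

To compute $N$, use Proposition 7 with $\phi=\pi$ on $(-\infty,-\frac12]$ and $\phi=0$ on $[\frac12,\infty)$. Then $K=0$, and (3) equals $1+\iota(g(U)-1)\iota^*$. Here $g:S^1\to S^1$ is continuous, has degree $\pm1$, and equals $1$ where $\mu>1-\sqrt3/2$. Replace $\mu$ by $t\min(\mu,\frac12)$ in the formula for $\iota$, and let $t$ decrease from $1$ to $0$. This is an admissible homotopy to $g(U)\oplus1$. Finally, deform $g(U)$ to $U^{\pm1}$ through functions of $U$. Since $U^*F+FU^*=U^*(UF+FU)U^*$, we have $\operatorname{ind}U^*=\operatorname{ind}U$. ∎

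Let $\gamma_1,\gamma_2,\gamma_3$ be the Pauli matrices, and let $\Theta$ be $i\gamma_2$ times complex conjugation. Choose a smooth nondecreasing $\vartheta$ with $\vartheta(r)=\arcsin r$ for small $r$ and $\vartheta(r)=\pi$ for $r\ge1$. Let $V$ be the translation-invariant unitary on $\ell^2(\mathbb Z^2;\mathbb C^2)$ with symbol
$$V(k)=-\exp\Big(i\vartheta(|k|)\frac{k\cdot\gamma}{|k|}\Big),\qquad k\in[-\pi,\pi]^2,\quad k\cdot\gamma=k_1\gamma_1+k_2\gamma_2 .$$
The symbol is smooth, has determinant $1$, and equals $1$ for $|k|\ge1$. The operator $V$ is self-dual.

Its $\mathbb Z_2$ index is $1$. Indeed, $\gamma_3V(k)$ describes a map $\mathbb T^2\to S^2$ of degree $\pm1$. So $R=\frac12(1+\gamma_3V)$ has Chern number $\pm1$, and $\operatorname{Ind}RFR=\pm1$ by the index theorem for the Chern number [BES]. The unitary $F$ maps $\ker R^\perp FR^\perp$ onto $\ker RF^*R$. By (1), $\dim\ker(VF+FV)$ is odd.

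*Proof of Theorem 3(a).* For the model $H_V$,
$$\sigma_j(0,\eta)=\frac{\eta^2}\pi\int\|p\,\partial_j\hat G(k)\,p\|_2^2\,\frac{dk}{4\pi^2}.$$
By Lemma 8, $\hat H_V(k)$ is invertible for $k\ne0$. Near $k=0$, $\hat G(k)$ is $\iota_k(k\cdot\gamma+i\eta)^{-1}\iota_k^*$ plus a term that is smooth uniformly in $\eta$.

The uniformly smooth terms change $\sqrt{\sigma_j}$ by $O(\eta\sqrt W)$. Derivatives of $\iota_k$ contribute $O(\eta/(|k|+\eta))$ to $\eta\,\partial_j\hat G$, and this tends to zero in $L^2$. Also $p\iota_k\to\iota_k$ uniformly near $k=0$. Hence
$$\lim_{\eta\downarrow0}\sigma_j(0,\eta)=\frac1\pi\int_{\mathbb R^2}\frac{2}{(|k|^2+1)^2}\frac{dk}{4\pi^2}=\frac1{2\pi^2}.$$

The model is also chiral, with $J=\gamma_3\oplus(-\gamma_3)$. The kernel of its AII operator $\mathcal F$ is the sum of the kernel and cokernel of its chiral one. So its chiral index is odd, and Theorem 1 forces it to be $\pm1$. Direct sums give every $N$. ∎

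## 7. A topological surface with pure point spectrum

By Lemma 8, Theorem 3(b) follows from the next result.

**Proposition 9.** There is an ergodic, covariant, short-range, self-dual unitary $U$ on some $\ell^2(\mathbb Z^2;\mathbb C^m)$, with $\operatorname{ind}U=1$, which almost surely has an orthonormal basis of rapidly decaying eigenvectors.

We move the index of $V$ to larger and larger scales, as in an Eilenberg swindle or in entanglement renormalization [Vi]. At each scale, three quarters of the remaining states are closed into finite orbits. The long-distance operations are carried out by wires. In the plane, the wires at large scales occupy a vanishing fraction of the sites, so there is room for all of them.

### Step 1: one renormalization

Grouping $2\times2$ blocks of sites turns $V$ into an operator on $\ell^2(\mathbb Z^2;\mathbb C^2\otimes\mathbb C^4)$. Its symbol is $V_1^\flat$, where for $0\le t\le1$
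$$V_t^\flat(k)=1+\Big(V\Big(\frac k{1+t}\Big)-1\Big)\otimes|e(tk)\rangle\langle e(tk)|,\qquad e(k)=\tfrac12\big(e^{ik\cdot r/2}\big)_{r\in\{0,1\}^2}.$$
These symbols equal $1$ for $|k|\ge2$. They form a smooth path of self-dual unitaries with determinant $1$.

Solve $\dot\Xi_t=\frac12\dot V_t^\flat(V_t^\flat)^{-1}\Xi_t$ with $\Xi_1=1$. Then $\Xi_tV_1^\flat\Xi_t^\tau=V_t^\flat$, because both sides solve the same linear differential equation. Compose $\Xi_0$ with a constant rotation in $SO(4)$ that takes $e(0)$ to the first basis vector. We obtain a null-homotopic $\Xi\in C^\infty(\mathbb T^2,SU(8))$ with
$$\Xi\,V_1^\flat\,\Xi^\tau=V\oplus1_6.\tag{10}$$

### Step 2: approximation by circuits

Call a symbol *elementary* if it is a constant unitary or one of the shifts $e^{\pm ik_j}1_2\oplus1_6$. We claim that the uniform distance from $\Xi$ to the set of products of $d$ elementary symbols is $O(d^{-q})$ for every $q$.

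Since $\Xi$ is null-homotopic, it is a finite product of exponentials of smooth $\mathfrak{su}(8)$-valued functions. It suffices to treat one such function. Truncate its Fourier series at $|x|\le M$, at a cost smaller than every power of $1/M$.

Fix a nonzero $Y_0\in\mathfrak{su}(8)$ that is off-diagonal for $\mathbb C^2\oplus\mathbb C^6$. Its unitary conjugates span the simple Lie algebra $\mathfrak{su}(8)$. Moreover, $2\cos(x\cdot k+\beta)Y_0$ is the sum of the two conjugates of $Y_0$ by $e^{\pm i(x\cdot k+\beta)}1_2\oplus1_6$. So the truncated function is a sum of $O(M^2)$ skew-adjoint terms $A_\alpha$, with $\sum\|A_\alpha\|$ bounded independently of $M$. Each $e^{tA_\alpha}$ is a product of $O(M)$ elementary symbols.

Suzuki's formula of even order $q$ approximates $\exp(t\sum A_\alpha)$ by a product of exponentials $e^{t'A_\alpha}$ with real $t'$. Each term is used at most $C_q$ times, and the error is at most $C_q(t\sum\|A_\alpha\|)^{q+1}$ (see [CSTWZ]). Apply it $M$ times with $t=1/M$. This gives error $O(M^{-q})$ with $O(M^4)$ elementary factors, which proves the claim.

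Choose nearly optimal products $\Lambda_n$ of $d_n=\lceil2^{n/2}\rceil$ elementary symbols, and put $R_n=\Xi\Lambda_n^{-1}$. For every $q$, the $x$-th Fourier coefficient of $R_n-1$ is bounded by $C_q2^{-nq}$. It is also bounded by $C_qd_n^q\langle x\rangle^{-q}$, because $\|\Lambda_n\|_{C^q}\le C_qd_n^q$. Taking geometric means,
$$|\widehat{(R_n-1)}(x)|\le C_q\,(2^n\langle x\rangle)^{-q}\quad\text{for all }q,n,x.\tag{11}$$
Thus the operators $R_n$, placed on lattices of spacing $2^n$, are short-range uniformly in $n$.

### Step 3: wires

A *slice* is a countable set of particles with positions in $\mathbb Z^2$. Each particle carries a copy of $(\mathbb C^2,\Theta)$. We construct slices with Hilbert spaces $\mathcal L_0,\mathcal L_1,\dots$, and unitary steps
$$w_t:\mathcal L_t\to\mathcal L_{t+1}\oplus\mathcal A_t .$$
Here $\mathcal A_t$ is the space of the particles discarded at step $t$, and is usually zero.

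The steps are grouped into levels $n=1,2,\dots$. Level $n$ starts with one particle at each point of a coset $(j,j)+2^{n-1}\mathbb Z^2$, with $0\le j<2^{n-1}$. In particular $\mathcal L_0=\ell^2(\mathbb Z^2;\mathbb C^2)$. The level has $d_n+1$ stages. Each stage carries the particles to a new coset $(j',j')+2^n\mathbb Z^2$, with $0\le j'<2^n$.

- The first stage brings the four particles of each $2\times2$ block to one point.
- Each later stage implements one elementary factor of $\Lambda_n$. It carries the particles at $(j,j)+2^ny$ to $(j',j')+2^ny$. For a shift, the first particle goes to the appropriate neighbouring point of the new coset instead. A constant unitary is applied on site, in one further step.
- After the last stage, one step applies $R_n$, and one step discards the last three particles at each point.

In each stage, every particle travels for exactly $2^{n+2}$ steps of length at most one. It moves first along its starting row and then along its target column. Spare time is used for one out-and-back excursion along the starting row and at most one pause. We choose the routes $2^n\mathbb Z^2$-periodically. Each particle visits any site a bounded number of times, and only boundedly many particles are close enough to reach it. So one stage visits each site a bounded number of times, uniformly in $n$.

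Choose $n_0$ with $\sum_{n\ge n_0}(d_n+1)2^{-n}<1$. For the stages of levels $n\ge n_0$, we can then choose the classes $j'+2^n\mathbb Z$ one after another so that they are pairwise disjoint. A stage uses only the columns of its own class and the rows of the preceding class. Hence **the total number of particles at a site, over all slices, is uniformly bounded**. Together with (11), this shows that $\bigoplus_tw_t$ is short-range.

Level $n$ implements $R_n\Lambda_n=\Xi$ exactly. By (10), there are therefore unitaries $V_t$ on $\mathcal L_t$ with
$$V_0=V,\qquad w_tV_tw_t^\tau=V_{t+1}\oplus1_{\mathcal A_t}.\tag{12}$$
At the start of each level, $V_t$ is a copy of $V$.

To obtain an ergodic family, take $\omega\in\varprojlim(\mathbb Z/2^n\mathbb Z)^2$ with Haar measure, and translate level $n$ by $\omega\bmod2^n$. These translations are compatible, by periodicity, and they preserve all the properties above.

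### Step 4: the unitary and its index

Take two copies $\mathcal L_t^\pm$ of each slice. Define $U$ on $\bigoplus_t(\mathcal L_t^+\oplus\mathcal L_t^-)$ as follows.

- It maps $\mathcal L_0^-$ to $\mathcal L_0^+$ by $V$.
- It maps $\mathcal L_{t+1}^-$ into $\mathcal L_t^-$ by $w_t^\tau$.
- If $\psi\in\mathcal L_t^+$ and $w_t\psi=(\psi',\alpha)$, then $U\psi$ is the sum of $\psi'\in\mathcal L_{t+1}^+$ and $w_t^\tau\alpha\in\mathcal L_t^-$.

Let $\xi$ be the on-site operator that exchanges the two copies. Then
$$\xi U=V\oplus w^\tau\zeta w .$$
Here $V$ acts on $\mathcal L_0^-$, and $w=\bigoplus_t(w_t\oplus1)$ acts on $\bigoplus_t(\mathcal L_t^+\oplus\mathcal L_{t+1}^-)$. The on-site operator $\zeta$ exchanges the outer summands of each $\mathcal L_{t+1}\oplus\mathcal A_t\oplus\mathcal L_{t+1}$. So $\xi U$ is a short-range unitary that is self-dual for $\Theta$. Hence $U$ is self-dual for the time reversal $\xi\Theta$, whose square is $-1$.

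The operators $\xi$ and $\zeta$ commute with $F$, and $w$ commutes with $F$ modulo compacts. So the anticommutator of $w^\tau\zeta w$ with $F$ is a self-dual compact perturbation of the invertible operator $2w^\tau\zeta Fw$. By (P),
$$\operatorname{ind}U=\operatorname{ind}V=1.$$

To obtain a constant fibre, order the particles at each site by their step and their periodic label. Then add copies of $(\mathbb C^4,\xi\Theta)$ on which $U=1$. The resulting family is covariant and has the same index.

### Step 5: the spectrum

By (12) and induction on $t$, the power $U^{2t+1}$ maps $\varphi\in\mathcal L_t^-$ to $V_t\varphi\in\mathcal L_t^+$. Let $\alpha\in\mathcal A_t$. Since $w_tV_tw_t^\tau\alpha=\alpha$, the vector $w_t^\tau\alpha\in\mathcal L_t^-$ is fixed by $U^{2t+2}$. If $\alpha$ is a coordinate vector, its orbit spans a finite-dimensional invariant space of rapidly decaying vectors. Let $\mathcal P$ be the closed span of all these spaces.

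We have $\mathcal L_t^-=w_t^\tau\mathcal A_t\oplus U\mathcal L_{t+1}^-$. Iterating, $\mathcal L_t^-$ is the orthogonal sum of a subspace of $\mathcal P$ and the space $\bigcap_lU^l\mathcal L_{t+l}^-$.

The projection onto $U^l\mathcal L_{t+l}^-$ is covariant. It has the same trace per unit area as the projection onto $\mathcal L_{t+l}^-$. That trace is $O(4^{-n})$ when step $t+l$ belongs to level $n$. So the intersection has trace zero, and it vanishes almost surely.

Thus $\mathcal P$ contains every $\mathcal L_t^-$, and also every $\mathcal L_t^+=U^{2t+1}\mathcal L_t^-$. Hence rapidly decaying eigenvectors span the whole space. Gram–Schmidt within each eigenspace gives the required basis. This proves Proposition 9 and Theorem 3(b). ∎
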